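\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{question*}{Question}
\renewcommand{\labelenumi}{(\alph{enumi})}
\numberwithin{equation}{section}

\title{A quartic Bochner formula and real homology spheres}
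\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Betti numbers $b_2,\ldots,b_{n-2}$ of a closed Riemannian manifold of dimension $n\geq21$ vanish if its curvature operator is $\frac54(n-5)$-positive. In the orientable case the manifold therefore has the Betti numbers of a connected sum of copies of $S^1\times S^{n-1}$, and it is a real homology sphere if $b_1=0$. The main tool is a Bochner formula which is quartic in the harmonic form.
\end{abstract}

\maketitle

\section*{Introduction}

The Bochner technique turns positivity of curvature into vanishing of cohomology. Positive Ricci curvature forces $b_1=0$ by \cite{Boc46}, and the work of Berger \cite{Ber61} and D.~Meyer \cite{Mey71} shows that a closed orientable manifold with positive curvature operator is a real homology sphere. Gallot-Meyer \cite{GM75} treated the nonnegative case. Ricci flow gives the diffeomorphism type if the curvature operator is $2$-positive, see B\"ohm-Wilking \cite{BW08}. For recent vanishing theorems under pinching of sectional and scalar curvature we refer to \cite{Ge26,LMP26,Zha26}.

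Let $\lambda_1\leq\ldots\leq\lambda_{\binom n2}$ be the eigenvalues of the curvature operator $\cR$ and put
\begin{align*}
\Sigma_k(\cR)=\lambda_1+\ldots+\lambda_{\lfloor k\rfloor}+(k-\lfloor k\rfloor)\lambda_{\lfloor k\rfloor+1}.
\end{align*}
One says that $\cR$ is $k$-positive if $\Sigma_k(\cR)>0$ and $k$-nonnegative if $\Sigma_k(\cR)\geq0$. These conditions become weaker as $k$ grows. All manifolds in this paper are connected.

Petersen-Wink \cite{PW21} obtained $b_p=b_{n-p}=0$ for $p\leq\frac n2$ from $(n-p)$-positivity, and hence a real homology sphere theorem for $k=\lceil\frac n2\rceil$. Wink \cite[Theorem A]{Win26} raised this to $k=\lceil\frac n2\rceil+\varepsilon(n)$ for $n\geq6$ and conjectured that $k=n-2$ suffices. The value $n-2$ is the limit of the classical method, since for every $k>n-2$ there is a $k$-positive algebraic curvature operator for which the Weitzenb\"ock curvature term on $2$-forms has a negative eigenvalue \cite[Theorem 2.7 and Example 5.2]{Win26}. Our main result passes this limit by an amount which is linear in $n$, in all degrees from $2$ to $n-2$.

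\begin{maintheorem}\label{Main}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq21$ whose curvature operator is $\frac54(n-5)$-positive. Then
\begin{align*}
b_2(M)=b_3(M)=\ldots=b_{n-2}(M)=0.
\end{align*}
In particular, if $M$ is orientable and $b_1(M)=0$, then $M$ is a real homology sphere.
\end{maintheorem}

For $n\geq22$ nothing can be said about $b_1$. Indeed, $S^1\times S^{n-1}$ has $k$-positive curvature operator for every $k>n-1$, and for these $k$ the condition is stable under connected sums by Hoelzel's surgery theorem \cite{Hoe16}. Thus, for $n-1<k\leq\frac54(n-5)$, the Betti numbers of closed orientable manifolds with $k$-positive curvature operator are exactly those of the connected sums of $b\geq0$ copies of $S^1\times S^{n-1}$.

At $k=n-1$ the Ricci curvature is positive, and Theorem \ref{Main} has the following consequence. The example $S^1\times S^{n-1}$ shows that $n-1$ cannot be increased.

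\begin{maintheorem}\label{Sphere}
Let $(M,g)$ be a closed orientable $n$-dimensional Riemannian manifold.
\begin{enumerate}
\item If $n\geq21$ and $\cR$ is $(n-1)$-positive, then $M$ is a real homology sphere.
\item If $n\geq22$ and $\cR$ is $(n-1)$-nonnegative, then $M$ is a real homology sphere or $\cR\geq0$ everywhere.
\end{enumerate}
\end{maintheorem}

Both theorems are derived from a statement about individual degrees.

\begin{maintheorem}\label{Degrees}
For $2\leq p\leq\frac n2$ set
\begin{align*}
k(p,n)=\begin{cases}
\frac13(4n-10)&\text{ if }p=2,\ n\geq13,\\[1mm]
\frac14(5n-18)&\text{ if }p=3,\ n\geq18,\\[1mm]
\frac14(5n-25)&\text{ if }p=4,\ n\geq21,\\[1mm]
\frac14\,p(n-p)&\text{ if }p\geq5.
\end{cases}
\end{align*}
Let $(M,g)$ be a closed $n$-dimensional Riemannian manifold with $k(p,n)$-nonnegative curvature operator. Then harmonic forms of degree $p$ and $n-p$ are parallel. If $\cR$ is $k(p,n)$-positive at one point, then $b_p(M)=b_{n-p}(M)=0$.
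\end{maintheorem}

The degrees $p=3,4$ are the critical ones. There the explicit estimate in \cite[Remark 3.7]{Win26} improves $n-p$ by the factor $(1-\frac1{128p^3})^{-1}$, while Theorem \ref{Degrees} asymptotically gains the factor $\frac54$.

We now explain the proof. Following Poor \cite{Poo80} and Wink \cite{Win26}, the curvature term in the Bochner formula is $\tr(\cR\cA_\omega)$, where the action operator $\cA_\omega\geq0$ is the quadratic form $\alpha\mapsto|\alpha\cdot\omega|^2$ on $\Lambda^2TM$. It is controlled by $k$-positivity if the largest eigenvalue of $\cA_\omega$ is at most $\frac1k\tr\cA_\omega$. The classical argument discards the term $|\nabla\omega|^2$. For $p\leq4$ we use this term to increase the trace.

To this end consider $\gamma(X,Y)=\la\iota_X\omega,\iota_Y\omega\ra$. If $\omega$ is harmonic, then the stress-energy tensor $\gamma-\frac12|\omega|^2g$ is divergence free, see \cite{KW84}. The commutation formula for symmetric $2$-tensors, as in Berger-Ebin \cite{BE69}, therefore bounds the integral of $\sum_{i<j}\sec(e_i,e_j)(\gamma_i-\gamma_j)^2$ by first derivatives of $\omega$. We absorb these derivatives in the Bochner formulas for $\|\gamma\|^2$ and $|\omega|^4$. The result, Theorem \ref{QuarticFormula}, is
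\begin{align*}
\int_M\tr(\cR\cB_\omega)+\frac1{12}|\omega|^2|\nabla\omega|^2\leq0
\end{align*}
for an operator $\cB_\omega\geq0$ which is quartic in $\omega$. Section \ref{SectionEigenvalues} shows that $\cB_\omega$ has a better ratio of trace to largest eigenvalue than $\cA_\omega$. The estimate adapts M.~Riesz's proof of Bernstein's inequality, see \cite[Chapter 11]{Boa54}. On K\"ahler manifolds, different modifications of the Bochner formula were recently used by Li-Ricci-Wink \cite{LRW26}.

For $p\geq5$ a pointwise estimate is enough, and we prove it in Section \ref{SectionHighDegree}. By Wink's duality \cite[Theorem 2.7]{Win26} it amounts to Conjecture A of \cite{Win26} with the constant $4$ in place of $2$. The proof uses the anticommutator method for cubic fermionic operators of Bell \cite{Bel62} and Christiansen \cite{Chr24}.

We do not prove Conjecture A itself, and Theorems \ref{Main} and \ref{Sphere} leave out the dimensions $n\leq20$. We also do not expect the slope $\frac54$ to be optimal. The curvature operator of $S^2\times S^{n-2}$ is $k$-positive for all $k>2(n-2)$, which suggests the following.

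\begin{question*}
Does Theorem \ref{Main} hold for $2(n-2)$-positive curvature operators if $n$ is large?
\end{question*}

\section{Preliminaries}

Let $V$ be an $n$-dimensional Euclidean vector space with orthonormal basis $e_1,\ldots,e_n$, identified with its dual. For endomorphisms we write $\|T\|^2=\tr(T^*T)$. We identify $\Lambda^2V$ with $\mathfrak{so}(V)$, so that $|\alpha|^2=\frac12\|\alpha\|^2$. Self-adjoint operators $\mathcal M$ on $\Lambda^2V$ are also regarded as bilinear forms, and $\mathcal M(\alpha)=\mathcal M(\alpha,\alpha)$.

Let $\varepsilon(v)$ and $\iota(v)$ be exterior and interior multiplication by $v$, and abbreviate $\varepsilon_i=\varepsilon(e_i)$, $\iota_i=\iota(e_i)$. An endomorphism $T$ acts on $\Lambda V=\bigoplus_p\Lambda^pV$ as the derivation
\begin{align*}
L_T=\sum_{i,j}T_{ij}\varepsilon_i\iota_j,\qquad L_T^*=L_{T^*},\qquad[L_S,L_T]=L_{[S,T]}.
\end{align*}
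The action operator of $\omega$ is $\cA_\omega(\alpha,\beta)=\la L_\alpha\omega,L_\beta\omega\ra$. If $\{\xi_a\}$ is an orthonormal eigenbasis of an algebraic curvature operator $\cR$ with eigenvalues $\{\lambda_a\}$, then the curvature term of the Lichnerowicz Laplacian is
\begin{align*}
\Ric_L=-\sum_a\lambda_aL_{\xi_a}^2,\qquad\la\Ric_L\omega,\omega\ra=\tr(\cR\cA_\omega),
\end{align*}
and $-\sum_aL_{\xi_a}^2=p(n-p)$ on $\Lambda^pV$. A harmonic form on a closed manifold satisfies $\sum_i\nabla^2_{i,i}\omega=\Ric_L\omega$. See \cite[Chapter 9]{Pet16} and \cite{PW21}.

We use the following weight principle.

\begin{lemma}[{\cite[Lemma 2.5]{Win26}}]\label{Weights}
If $1\leq k\leq\binom n2$ and $0\leq\cB\leq\frac{\tr\cB}k\id$, then $\tr(\cR\cB)\geq\frac{\tr\cB}k\Sigma_k(\cR)$.
\end{lemma}

For a self-adjoint operator $\mathcal M=\sum_a\mu_a\xi_a\otimes\xi_a$ on $\Lambda^2V$ and a symmetric endomorphism $h$ of $V$ put
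\begin{align*}
\Ric_{\mathcal M}=\sum_a\mu_a\xi_a^*\xi_a,\qquad D_h\alpha=h\alpha+\alpha h.
\end{align*}
Then $\tr(D_h\mathcal M)=\tr(h\Ric_{\mathcal M})$, and $\Ric_\cR$ is the Ricci endomorphism of $\cR$. The first Bianchi identity gives
\begin{align}\label{Bianchi}
\sum_a\lambda_a\,\xi_a\wedge\xi_a=0,\qquad\cR\alpha=\sum_a\lambda_a\,\xi_a\alpha\xi_a^*.
\end{align}
It is preserved when the curvature tensor is pulled back by an endomorphism. Hence $\Lambda^2(\id+\tau h)\,\cR\,\Lambda^2(\id+\tau h)$ and its derivative $D_h\cR+\cR D_h$ at $\tau=0$ are algebraic curvature operators. Finally, let
\begin{align*}
\cR^\#=\frac12\sum_{a,b}\lambda_a\lambda_b\,[\xi_a,\xi_b]\otimes[\xi_a,\xi_b].
\end{align*}
Then $\cR^2+\cR^\#$ is an algebraic curvature operator of trace $\frac12\|\Ric_\cR\|^2$, see \cite{Ham86,BW08}.

\section{The quartic Bochner formula}

In this section and the next, $p\in\{2,3,4\}$ and
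\begin{align*}
t=1\ \text{ if }p=2,3,\qquad t=\frac43\ \text{ if }p=4.
\end{align*}
For $\omega\in\Lambda^pV$ let $\gamma_{jk}=\la\iota_j\omega,\iota_k\omega\ra$. Then $\la\omega,L_T\omega\ra=\tr(\gamma T)$, $\tr\gamma=p|\omega|^2$ and $0\leq\gamma\leq|\omega|^2\id$. In particular $L_\gamma\geq0$. The eigenvalues of $\gamma$ are denoted by $\gamma_j$.

\begin{definition}
Define self-adjoint operators on $\Lambda^2V$ by the quadratic forms
\begin{align*}
\cF_\omega(\alpha)=\la L_\alpha\omega,L_\alpha L_\gamma\omega\ra,\qquad\cC_\omega(\alpha)=\frac12\|[\alpha,\gamma]\|^2,
\end{align*}
and set $\cB_\omega=\cF_\omega+t\,\cC_\omega+\frac t2|\omega|^2\cA_\omega$.
\end{definition}

In an eigenbasis of $\gamma$, the operator $\cC_\omega$ is diagonal with eigenvalue $(\gamma_i-\gamma_j)^2$ on $e_i\wedge e_j$.

\begin{proposition}\label{TraceB}
We have $\cB_\omega\geq\frac t2|\omega|^2\cA_\omega\geq0$. If $|\omega|=1$ and $s=\|\gamma\|^2$, then
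\begin{align*}
\tr\cB_\omega=p(n-p)\Big(s+\frac t2\Big)+t(ns-p^2).
\end{align*}
\end{proposition}
\begin{proof}
The endomorphism $h=[\alpha,\gamma]$ is symmetric, and
\begin{align*}
2\la L_\alpha\omega,L_h\omega\ra=\la\omega,[L_h,L_\alpha]\omega\ra=\tr(\gamma[h,\alpha])=\|h\|^2.
\end{align*}
Since $L_\alpha L_\gamma=L_\gamma L_\alpha+L_h$, it follows that $\cF_\omega(\alpha)=\la L_\alpha\omega,L_\gamma L_\alpha\omega\ra+\cC_\omega(\alpha)\geq0$. The traces of $\cF_\omega$, $\cC_\omega$ and $\cA_\omega$ are $p(n-p)s$, $\sum_{i<j}(\gamma_i-\gamma_j)^2=ns-p^2$ and $p(n-p)$, respectively.
\end{proof}

The next two lemmas estimate the derivative of $\gamma$. They are needed only for $p=4$, where $t>1$.

\begin{lemma}\label{Interpolation}
Let $\omega\in\Lambda^pV$ and let $e_1,\ldots,e_n$ be an eigenbasis of $\gamma$. Every real endomorphism $T$ satisfies
\begin{align*}
|L_T\omega|^2\leq\sum_{j,k}\big(\gamma_k+(p-1)\sqrt{\gamma_j\gamma_k}\big)T_{jk}^2.
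\end{align*}
\end{lemma}
\begin{proof}
Embed $\Lambda^pV$ isometrically in $V^{\otimes p}$ as the alternating tensors, and let $T^{(m)}$ act on the $m$-th factor. Then $L_T=\sum_mT^{(m)}$ and $p|T^{(1)}\omega|^2=\|T\gamma^{1/2}\|^2$, so
\begin{align*}
|L_T\omega|^2=\sum_{j,k}\gamma_kT_{jk}^2+(p-1)\beta(T^*,T),\quad\text{where }\ \beta(S,S')=p\la S^{(1)}S'^{(2)}\omega,\omega\ra.
\end{align*}
Extend $\beta$ complex bilinearly and let $\tilde\gamma=\gamma+\delta\id$ with $\delta>0$. As $S^{(1)}$ and $S'^{(2)}$ commute, Cauchy-Schwarz gives the two bounds
\begin{align*}
|\beta(S,S')|\leq\|\tilde\gamma^{1/2}S\|\,\|S'\tilde\gamma^{1/2}\|,\qquad|\beta(S,S')|\leq\|S\tilde\gamma^{1/2}\|\,\|\tilde\gamma^{1/2}S'\|.
\end{align*}
With $U=\tilde\gamma^{1/4}T\tilde\gamma^{1/4}$, the entire function
\begin{align*}
\phi(\zeta)=\beta\big(\tilde\gamma^{-\zeta/2}U^*\tilde\gamma^{-(1-\zeta)/2},\ \tilde\gamma^{-(1-\zeta)/2}U\tilde\gamma^{-\zeta/2}\big)
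\end{align*}
is bounded on the strip $0\leq\operatorname{Re}\zeta\leq1$, and $|\phi|\leq\|U\|^2$ on both boundary lines. The three lines theorem yields $\beta(T^*,T)=\phi(\frac12)\leq\|U\|^2$. Now let $\delta\to0$.
\end{proof}

\begin{lemma}\label{Derivative}
For $\omega,\chi\in\Lambda^4V$ set $S_{jk}=\la\iota_j\chi,\iota_k\omega\ra$. Then
\begin{align*}
\|S+S^*\|^2\leq\frac72|\omega|^2|\chi|^2+6\la\chi,L_\gamma\chi\ra.
\end{align*}
\end{lemma}
\begin{proof}
Assume $|\omega|=1$ and use an eigenbasis of $\gamma$. Note that $S_{jk}=0$ if $\gamma_k=0$. The sums over $k$ below omit these indices. Put $v_{jk}=\gamma_k+3\sqrt{\gamma_j\gamma_k}$. We claim that
\begin{align}\label{TwoBounds}
\sum_{j,k}\frac{S_{jk}^2}{v_{jk}}\leq|\chi|^2,\qquad\sum_{j,k}\frac{\gamma_j}{\gamma_k}S_{jk}^2\leq\la\chi,L_\gamma\chi\ra.
\end{align}
For $T_{jk}=S_{jk}/v_{jk}$ the first sum equals $\la\chi,L_T\omega\ra$, and it is at least $|L_T\omega|^2$ by Lemma \ref{Interpolation}. This gives the first bound. The second is Bessel's inequality for $\iota_j\chi$ and the orthonormal forms $\iota_k\omega/\sqrt{\gamma_k}$.

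Add the inequalities \eqref{TwoBounds} with weights $\frac72$ and $6$. The coefficient of $S_{kk}^2$ is larger than $4$. Let $j\neq k$ with $\gamma_j\leq\gamma_k$ and $0<\gamma_k\leq1$, and set $x=\sqrt{\gamma_j/\gamma_k}\in[0,1]$. Since $\frac1{1+3x}\geq\frac34(1-x)$, the coefficient of $S_{jk}^2$ is at least
\begin{align*}
\frac7{2(1+3x)}+6x^2\geq2+x^2+\Big(\frac58-\frac{21}8x+5x^2\Big)\geq2+x^2.
\end{align*}
If $x=0$, then $S_{kj}=0$. Otherwise the coefficient of $S_{kj}^2$ is at least $6/x^2$. As $\frac1{2+x^2}+\frac{x^2}6\leq\frac12$, in both cases the two terms add up to at least $2(S_{jk}+S_{kj})^2$.
\end{proof}

\begin{theorem}\label{QuarticFormula}
If $\omega$ is a harmonic $p$-form on a closed Riemannian manifold and $p\in\{2,3,4\}$, then
\begin{align*}
\int_M\tr(\cR\cB_\omega)+\frac1{12}|\omega|^2|\nabla\omega|^2\leq0.
\end{align*}
\end{theorem}
\begin{proof}
Set $X=\frac12\nabla|\omega|^2$ and $\Gamma_{ijk}=\nabla_i\gamma_{jk}=\la\iota_j\nabla_i\omega,\iota_k\omega\ra+\la\iota_j\omega,\iota_k\nabla_i\omega\ra$. From $\sum_i\nabla^2_{i,i}\omega=\Ric_L\omega$ we obtain
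\begin{align}
\frac14\Delta|\omega|^4&=|\omega|^2|\nabla\omega|^2+2|X|^2+|\omega|^2\tr(\cR\cA_\omega),\label{FirstFormula}\\
\frac14\Delta\|\gamma\|^2&=\frac12\|\Gamma\|^2+\sum_i\la\nabla_i\omega,L_\gamma\nabla_i\omega\ra+\tr(\cR\cF_\omega),\label{SecondFormula}
\end{align}
where $\|\Gamma\|^2=\sum\Gamma_{ijk}^2$.

In an eigenbasis of $\gamma$, the Ricci identity reads
\begin{align*}
\sum_{i,j,k}\gamma_{jk}\big(\nabla^2_{i,j}\gamma_{ik}-\nabla^2_{j,i}\gamma_{ik}\big)=\sum_{i\neq j}\sec(e_i,e_j)(\gamma_j^2-\gamma_i\gamma_j)=\tr(\cR\cC_\omega).
\end{align*}
Integration by parts gives $\int_M\tr(\cR\cC_\omega)=\int_M|\Div\gamma|^2-\sum\Gamma_{ijk}\Gamma_{jik}$. Because $\omega$ is closed and coclosed,
\begin{align*}
(\Div\gamma)_k=\Big\la\sum_i\iota_i\nabla_i\omega,\iota_k\omega\Big\ra+\la\omega,\nabla_k\omega-\iota_kd\omega\ra=X_k.
\end{align*}
Moreover, $\Gamma_{ijk}$ is symmetric in $j,k$, and therefore
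\begin{align*}
0\leq\sum(\Gamma_{ijk}+\Gamma_{jki}+\Gamma_{kij})^2=3\|\Gamma\|^2+6\sum\Gamma_{ijk}\Gamma_{jik}.
\end{align*}
Hence
\begin{align}\label{ThirdFormula}
\int_M\tr(\cR\cC_\omega)\leq\int_M|X|^2+\frac12\|\Gamma\|^2.
\end{align}
Combine \eqref{FirstFormula}, \eqref{SecondFormula} and \eqref{ThirdFormula} with weights $\frac t2$, $1$ and $t$. The terms $|X|^2$ cancel, and we get
\begin{align*}
\int_M\tr(\cR\cB_\omega)\leq\int_M\frac{t-1}2\|\Gamma\|^2-\sum_i\la\nabla_i\omega,L_\gamma\nabla_i\omega\ra-\frac t2|\omega|^2|\nabla\omega|^2.
\end{align*}
For $t=1$ this implies the claim. For $p=4$ and $t=\frac43$, Lemma \ref{Derivative} with $\chi=\nabla_i\omega$ bounds the integrand by $(\frac7{12}-\frac23)|\omega|^2|\nabla\omega|^2$.
\end{proof}

\section{The largest eigenvalue of the quartic operator}\label{SectionEigenvalues}

Fix $\omega\in\Lambda^pV$ with $|\omega|=1$ and let $s=\|\gamma\|^2$. A unit vector $\alpha\in\Lambda^2V$ has a normal form $\alpha=\sum_ja_je_{2j-1}\wedge e_{2j}$ with $a_1\geq a_2\geq\ldots\geq0$ and $\sum_ja_j^2=1$. Choose a unitary basis of $V\otimes\mathbb C$ in which $\alpha$ is diagonal with eigenvalues $\sqrt{-1}\,\theta_r$. The $\theta_r$ are the numbers $\pm a_j$ and, if $n$ is odd, zero. The eigenvalues of $L_\alpha$ on $p$-forms are $\sqrt{-1}\sum_{r\in I}\theta_r$ with $|I|=p$, and thus
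\begin{align}\label{NormAction}
\|L_\alpha\|_{\mathrm{op}}\leq a_1+\ldots+a_p\leq\sqrt p.
\end{align}

\begin{lemma}\label{BoundA}
$\cA_\omega\leq\min\{p,\sqrt{2ps}\}\id$.
\end{lemma}
\begin{proof}
The bound by $p$ is \eqref{NormAction} and is due to \cite{PW21}. For $h=(\alpha^*\alpha)^{1/2}$ the operator $L_h$ has the eigenvalues $\sum_{r\in I}|\theta_r|$ in the same basis. Hence $-L_\alpha^2\leq\sqrt p\,L_h$ and $\cA_\omega(\alpha)\leq\sqrt p\,\tr(\gamma h)\leq\sqrt p\,\|\gamma\|\,\|h\|=\sqrt{2ps}$.
\end{proof}

\begin{lemma}\label{Riesz}
If $\ell\geq a_1+\ldots+a_p$ and $\ell\geq\frac{1+t}{\sqrt2}$, then
\begin{align*}
\cF_\omega(\alpha)+t\,\cC_\omega(\alpha)\leq s\big(\ell^2+a_1\max\{0,(1+t)a_1-\ell\}\big).
\end{align*}
\end{lemma}
\begin{proof}
With $\kappa_m=\frac{2\ell^2}{\pi^2m^2}$, the Fourier series of a parabola is
\begin{align}\label{Fourier}
\ell^2-\theta^2=\sum_{m\in\mathbb Z\setminus\{0\}}\kappa_m\Big(1-(-1)^m\cos\frac{m\pi\theta}\ell\Big),\qquad|\theta|\leq\ell.
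\end{align}
By \eqref{NormAction} it follows that $\ell^2+L_\alpha^2=\sum_{m\neq0}\kappa_m(1-U_m)$ on $\Lambda^pV$, where $U_m=(-1)^m\exp(\frac{m\pi}\ell L_\alpha)$. Let $\gamma_{rl}$ be the entries of $\gamma$ in the unitary eigenbasis of $\alpha$ and put $\tau_{rl}=|\theta_r-\theta_l|$. The tensor $\gamma$ associated to $U_m\omega$ is the conjugate of $\gamma$ by $\exp(\frac{m\pi}\ell\alpha)$. Since $L_\gamma\geq0$, we obtain
\begin{align*}
2\la(1-U_m)\omega,L_\gamma\omega\ra&=\la(1-U_m)\omega,L_\gamma(1-U_m)\omega\ra+s-\la U_m\omega,L_\gamma U_m\omega\ra\\
&\geq\sum_{r,l}|\gamma_{rl}|^2\Big(1-\cos\frac{m\pi\tau_{rl}}\ell\Big).
\end{align*}
Multiply by $\kappa_m$ and sum over $m$. As $\tau_{rl}\leq2a_1\leq2\ell$, we may use \eqref{Fourier} at $\theta=\ell-\tau_{rl}$ and find
\begin{align*}
\ell^2s-\cF_\omega(\alpha)=\la(\ell^2+L_\alpha^2)\omega,L_\gamma\omega\ra\geq\frac12\sum_{r,l}|\gamma_{rl}|^2\tau_{rl}(2\ell-\tau_{rl}).
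\end{align*}
Together with $\cC_\omega(\alpha)=\frac12\sum|\gamma_{rl}|^2\tau_{rl}^2$ this shows
\begin{align*}
\cF_\omega(\alpha)+t\,\cC_\omega(\alpha)\leq\ell^2s+\frac12\sum_{r,l}|\gamma_{rl}|^2\tau_{rl}\big((1+t)\tau_{rl}-2\ell\big).
\end{align*}
Number the basis so that $\theta_1=a_1$ and $\theta_2=-a_1$. If $\{r,l\}\neq\{1,2\}$, then $\tau_{rl}\leq a_1+a_2\leq\sqrt2$ and the corresponding term is nonpositive. For the two remaining terms $\tau_{12}=2a_1$, and $\gamma\geq0$ implies $2|\gamma_{12}|^2\leq\gamma_{11}^2+\gamma_{22}^2$, hence $2|\gamma_{12}|^2\leq\frac s2$.
\end{proof}

\begin{proposition}\label{BoundFC}
For $p\in\{2,3,4\}$ we have $\cF_\omega+t\,\cC_\omega\leq ps\,\id$.
\end{proposition}
\begin{proof}
(a) Let $p=4$ and $t=\frac43$. If $a_1\leq\frac67$, apply Lemma \ref{Riesz} with $\ell=2$. If $a_1>\frac67$, then
\begin{align*}
a_1+\ldots+a_4\leq a_1+\sqrt{3(1-a_1^2)}\leq\frac{6+\sqrt{39}}7<\frac74,
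\end{align*}
and $\ell=\frac74$ gives the bound $(\frac{49}{16}+\frac7{12})s<4s$.

(b) Let $p=3$ and $t=1$. If $a_1\leq\frac{\sqrt3}2$, take $\ell=\sqrt3$. Otherwise
\begin{align*}
a_1+a_2+a_3\leq a_1+\sqrt{2(1-a_1^2)}\leq\frac{\sqrt3+\sqrt2}2<\frac85,
\end{align*}
and $\ell=\frac85$ gives the bound $(\frac{64}{25}+\frac25)s<3s$.

(c) Let $p=2$ and $t=1$. Regard $\omega$ as a skew-symmetric endomorphism with unitary eigenbasis $\{u_r\}$ and eigenvalues $\sqrt{-1}\,x_r$. Then $\gamma=-\omega^2$, $L_\gamma\omega=-2\omega^3$ and $s=\sum_rx_r^4$. Since $L_\alpha\omega=[\alpha,\omega]$, the operators $\cF_\omega$ and $\cC_\omega$ are diagonal in the basis $u_r\wedge u_l$. With $x=x_r$ and $y=x_l$, their eigenvalues are $2(x+y)(x^3+y^3)$ and $(x^2-y^2)^2$. Both vanish if $y=-x$. Otherwise $s\geq2(x^4+y^4)$, because the $x_r$ come in pairs of opposite sign, and the claim follows from
\begin{equation*}
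4(x^4+y^4)-2(x+y)(x^3+y^3)-(x^2-y^2)^2=(x-y)^2(x^2+y^2).\qedhere
\end{equation*}
\end{proof}

\begin{theorem}\label{BoundB}
Let $p\in\{2,3,4\}$ and let $k=k(p,n)$ be as in Theorem \ref{Degrees}. Every $\omega\in\Lambda^pV$ satisfies
\begin{align*}
0\leq\cB_\omega\leq\frac{\tr\cB_\omega}k\id.
\end{align*}
\end{theorem}
\begin{proof}
Assume $|\omega|=1$ and write $s=\frac p2\sigma^2$ with $\sigma>0$. By Lemma \ref{BoundA} and Proposition \ref{BoundFC}, the largest eigenvalue of $\cB_\omega$ is at most $\Lambda=ps+\frac{tp}2\min\{1,\sigma\}$. Proposition \ref{TraceB} gives
\begin{align*}
\frac2p(\tr\cB_\omega-k\Lambda)=\big(p(n-p)+tn-kp\big)\sigma^2+t(n-3p)-tk\min\{1,\sigma\}.
\end{align*}
For $\sigma\leq1$ the right-hand side equals
\begin{align*}
&\tfrac13(1-\sigma)\big(3n-18-(n+8)\sigma\big)&&\text{if }p=2,\\
&\tfrac14(1-\sigma)\big(4n-36-(n+18)\sigma\big)&&\text{if }p=3,\\
&\tfrac13\big((n-21)(1-\sigma)(4-\sigma)+48\sigma^2-80\sigma+36\big)&&\text{if }p=4.
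\end{align*}
These expressions are nonnegative for $n\geq13$, $n\geq18$ and $n\geq21$, respectively. In each case the coefficient of $\sigma^2$ is positive, so the right-hand side is increasing for $\sigma\geq1$.
\end{proof}

\section{The curvature term in higher degrees}\label{SectionHighDegree}

Write $\cR=\cR_+-\cR_-$ for the decomposition of $\cR$ into its positive and negative part. The aim of this section is the following estimate.

\begin{theorem}\label{Four}
Every algebraic curvature operator satisfies $\Ric_L\geq-4\tr(\cR_-)$ on $\Lambda V$.
\end{theorem}

We use the two Clifford multiplications $c(v)=\varepsilon(v)-\iota(v)$ and $\bar c(v)=\varepsilon(v)+\iota(v)$ on $\Lambda V$. They anticommute with each other. The operator $c(v)$ is skew-adjoint with square $-|v|^2$, and $\bar c(v)$ is self-adjoint with square $|v|^2$. For $\alpha\in\mathfrak{so}(V)$ and $T\in\operatorname{End}(V)$ set
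\begin{align*}
x_\alpha=-\frac14\sum\alpha_{ij}c_ic_j,\quad y_\alpha=\frac14\sum\alpha_{ij}\bar c_i\bar c_j,\quad z_\alpha=x_\alpha-y_\alpha,\quad w_T=\frac12\sum T_{ij}c_i\bar c_j.
\end{align*}
Then $x$ and $y$ are commuting representations of $\mathfrak{so}(V)$ by skew-adjoint operators, and $w_T$ is self-adjoint. With $\varepsilon_\alpha=\frac12\sum\alpha_{ij}\varepsilon_i\varepsilon_j$ and $h$ symmetric, expanding the definitions gives
\begin{align*}
L_\alpha=x_\alpha+y_\alpha,\quad z_\alpha=\varepsilon_\alpha^*-\varepsilon_\alpha,\quad w_\alpha=\varepsilon_\alpha^*+\varepsilon_\alpha,\quad w_h=L_h-\tfrac12\tr h.
\end{align*}
Write $\{S,T\}=ST+TS$. From $[x_\alpha,c(v)]=c(\alpha v)$ and $[y_\alpha,\bar c(v)]=\bar c(\alpha v)$ we get
\begin{align}\label{Commutators}
[z_\alpha,z_\beta]=L_{[\alpha,\beta]},\qquad[z_\alpha,L_\beta]=z_{[\alpha,\beta]},\qquad[z_\alpha,w_T]=w_{\{\alpha,T\}}.
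\end{align}
An index $a$ will stand for the eigenvector $\xi_a$ of $\cR$. The operators $x_\alpha^2+\frac14|\alpha|^2$, $y_\alpha^2+\frac14|\alpha|^2$ and $\varepsilon_\alpha^2$ depend linearly on $\alpha\wedge\alpha$. So \eqref{Bianchi} implies $\sum\lambda_ax_a^2=\sum\lambda_ay_a^2=-\frac14\tr\cR$ and $\sum\lambda_a\varepsilon_{\xi_a}^2=0$. Consequently,
\begin{align}\label{TwoExpressions}
\Ric_L=\tr\cR+\sum_a\lambda_az_a^2=\tr\cR-\sum_a\lambda_aw_a^2.
\end{align}

Let $\omega$ be a unit form of pure degree. Put $\cA=\cA_\omega$ and
\begin{align*}
\cA'(\alpha,\beta)=\la z_\alpha\omega,z_\beta\omega\ra=\la w_\alpha\omega,w_\beta\omega\ra.
\end{align*}
For degree reasons $L_\alpha\omega\perp z_\beta\omega$, and hence
\begin{align}\label{Gram}
4\la y_\alpha\omega,y_\beta\omega\ra=(\cA+\cA')(\alpha,\beta),\qquad4\la x_\alpha\omega,y_\beta\omega\ra=(\cA-\cA')(\alpha,\beta).
\end{align}
By \eqref{TwoExpressions}, $\tr(\mathcal Q(\cA+\cA'))=\tr\mathcal Q$ for every algebraic curvature operator $\mathcal Q$. Define symmetric endomorphisms $E$ and $E'$ of $V$ by requiring
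\begin{align*}
\tr(hE)=\tr(D_h\cR\cA),\qquad\tr(hE')=\tr(D_h\cR\cA')
\end{align*}
for all symmetric $h$. The choice $\mathcal Q=D_h\cR+\cR D_h$ shows that $E+E'=\Ric_\cR$. Finally, let
\begin{align*}
q(\alpha,\beta)=|L_{[\alpha,\beta]}\omega|^2+|w_{\{\alpha,\beta\}}\omega|^2.
\end{align*}

\begin{lemma}\label{Cubic}
$\tr(\cR^\#\cA)\leq\tr(EE')$.
\end{lemma}
\begin{proof}
Consider the self-adjoint operators $u_i=\sum_a\lambda_ac(\xi_ae_i)y_a$. The Clifford relations give
\begin{align*}
\sum_ic(\xi_ae_i)c(\xi_be_i)=-2\delta_{ab}+2x_{[\xi_a,\xi_b]},\qquad\sum_ic(he_i)c(\xi_ae_i)=2x_{D_h\xi_a}.
\end{align*}
Therefore $\sum_iu_i^2=-2\sum_a\lambda_a^2y_a^2+\sum_{a,b}\lambda_a\lambda_bx_{[\xi_a,\xi_b]}y_{[\xi_a,\xi_b]}$, and \eqref{Gram} yields
\begin{align*}
\sum_i|u_i\omega|^2&=\frac12\tr\big(\cR^2(\cA+\cA')\big)-\frac12\tr\big(\cR^\#(\cA-\cA')\big)\\
&=\frac12\tr(\cR^2+\cR^\#)-\tr(\cR^\#\cA)=\frac14\|E+E'\|^2-\tr(\cR^\#\cA).
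\end{align*}
In the same way,
\begin{align*}
\sum_i\la c(he_i)\omega,u_i\omega\ra=\frac12\tr\big(D_h\cR(\cA-\cA')\big)=\frac12\tr\big(h(E-E')\big).
\end{align*}
Since $\sum_i|c(he_i)\omega|^2=\|h\|^2$, Cauchy-Schwarz with $h=E-E'$ shows that $\frac14\|E-E'\|^2\leq\sum_i|u_i\omega|^2$.
\end{proof}

\begin{lemma}\label{SecondVariation}
If $\omega$ is an eigenform for the lowest eigenvalue of $\Ric_L$ on $\Lambda V$, then every $\xi\in\Lambda^2V$ satisfies
\begin{align*}
\sum_a\lambda_a\,q(\xi,\xi_a)\leq2\tr(E'\xi^*\xi).
\end{align*}
\end{lemma}
\begin{proof}
If $\mu_0$ is the lowest eigenvalue, then
\begin{align*}
Z=\frac12\la\omega,[z_\xi,[z_\xi,\Ric_L]]\omega\ra=\la z_\xi\omega,(\Ric_L-\mu_0)z_\xi\omega\ra\geq0.
\end{align*}
We compute $Z$ from each of the two expressions \eqref{TwoExpressions}, using \eqref{Commutators}:
\begin{align*}
Z&=-\sum_a\lambda_a\Big(\cA'\big([\xi,[\xi,\xi_a]],\xi_a\big)+|L_{[\xi,\xi_a]}\omega|^2\Big),\\
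Z&=-\sum_a\lambda_a\Big(\cA'\big(\{\xi,\{\xi,\xi_a\}\},\xi_a\big)+|w_{\{\xi,\xi_a\}}\omega|^2\Big).
\end{align*}
The claim follows by adding these, as $[\xi,[\xi,\beta]]+\{\xi,\{\xi,\beta\}\}=-2D_{\xi^*\xi}\beta$.
\end{proof}

\begin{lemma}\label{NegativePart}
Write $\cR_-=\sum_a\nu_a\xi_a\otimes\xi_a$, $r=\Ric_{\cR_-}$ and $\rho=\Ric_{\cR_++\cR_-}$. Then
\begin{align*}
\sum_{a,b}\nu_a\nu_b\,q(\xi_a,\xi_b)\leq4\tr(\cR_-^2)+\|r\|^2\leq2\tr(\rho r)+\|r\|^2.
\end{align*}
\end{lemma}
\begin{proof}
Set $F_{ab}=L_{\xi_a\xi_b^*}=\sum_i\varepsilon(\xi_ae_i)\iota(\xi_be_i)$. Then $F_{ab}-\delta_{ab}=-\frac12(L_{[\xi_a,\xi_b]}+w_{\{\xi_a,\xi_b\}})$. The first summand is skew and the second is symmetric in $a,b$. Hence
\begin{align*}
\sum_{a,b}\nu_a\nu_b\,q(\xi_a,\xi_b)&=4\sum_{a,b}\nu_a\nu_b|(F_{ab}-\delta_{ab})\omega|^2\\
&=4\tr(\cR_-^2)-4\sum_{a,b}\nu_a\nu_b\la\omega,F_{ab}^*(2\delta_{ab}-F_{ab})\omega\ra.
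\end{align*}
Note that $2\delta_{ab}-F_{ab}=\sum_j\iota(\xi_be_j)\varepsilon(\xi_ae_j)$. Put $G_{ij}=\sum_b\nu_b\varepsilon(\xi_be_i)\iota(\xi_be_j)$. Interchanging the two interior multiplications gives
\begin{align*}
\sum_{a,b}\nu_a\nu_bF_{ab}^*(2\delta_{ab}-F_{ab})=-\sum_{i,j}G_{ij}\sum_a\nu_a\iota(\xi_ae_i)\varepsilon(\xi_ae_j)=\sum_{i,j}G_{ij}(G_{ij}^*-r_{ij}).
\end{align*}
The value of this operator on $\omega$ is $\sum_{i,j}|G_{ij}^*\omega|^2-r_{ij}\la G_{ij}^*\omega,\omega\ra\geq-\frac14\|r\|^2$, which proves the first inequality.

By \eqref{Bianchi} and Cauchy-Schwarz, $|\cR(\alpha)|\leq\frac12\sum_a|\lambda_a|\,\|\xi_a\alpha\|^2=\frac12\tr(\rho\,\alpha^*\alpha)$. Thus $\tr(\cR_-^2)=-\sum_b\nu_b\cR(\xi_b)\leq\frac12\tr(\rho r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Four}]
Minimize $\tr(\cR\cA_\omega)+4\tr\cR_-$ over all unit forms $\omega$ of pure degree and all algebraic curvature operators with $\tr(\cR_++\cR_-)=1$. Suppose that the minimum is $-\mu<0$, and fix a minimizing pair. Since $\Ric_L$ preserves degrees, $\omega$ is an eigenform for its lowest eigenvalue on $\Lambda V$. By homogeneity,
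\begin{align*}
\tr(\mathcal Q\cA)+\mu\tr\mathcal Q_++(4+\mu)\tr\mathcal Q_-\geq0
\end{align*}
for all algebraic curvature operators $\mathcal Q$, with equality for $\mathcal Q=\cR$.

Let $h$ be symmetric, $W=\Lambda^2(\id+\tau h)$ and $\mathcal Q=W\cR W$. As $W\cR_\pm W\geq0$, we have $\tr\mathcal Q_\pm\leq\tr(W\cR_\pm W)$. So the function
\begin{align*}
\tau\mapsto\tr(W\cR W\cA)+\mu\tr(W\cR_+W)+(4+\mu)\tr(W\cR_-W)
\end{align*}
is nonnegative and vanishes at $\tau=0$. Its derivative at $\tau=0$ vanishes for every $h$. In the notation of Lemma \ref{NegativePart} this means
\begin{align}\label{EulerLagrange}
-E=4r+\mu\rho,\qquad E'=\Ric_\cR-E=(1+\mu)\rho+2r.
\end{align}

Now put
\begin{align*}
K=\sum_{\lambda_a>0}\ \sum_b\lambda_a\nu_b\,q(\xi_a,\xi_b).
\end{align*}
In $\tr(\cR^\#\cA)=\frac12\sum\lambda_a\lambda_b|L_{[\xi_a,\xi_b]}\omega|^2$ only eigenvalues of opposite sign contribute negatively, so $\tr(\cR^\#\cA)\geq-K$. Lemma \ref{Cubic} and \eqref{EulerLagrange} imply
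\begin{align*}
K\geq-\tr(EE')=4\tr(rE')+\mu\tr(\rho E')>4\tr(rE').
\end{align*}
On the other hand, apply Lemma \ref{SecondVariation} to $\xi=\xi_b$, multiply by $\nu_b$ and sum over $b$. With Lemma \ref{NegativePart} and \eqref{EulerLagrange} we obtain
\begin{align*}
K\leq2\tr(rE')+2\tr(\rho r)+\|r\|^2\leq4\tr(rE').
\end{align*}
This is a contradiction.
\end{proof}

\begin{corollary}\label{HighDegree}
If $0<p<n$ and $k=\frac14p(n-p)$, then $\Ric_L\geq4\Sigma_k(\cR)$ on $\Lambda^pV$.
\end{corollary}
\begin{proof}
For $\lambda=\lambda_{\lfloor k\rfloor+1}$ we have $\Sigma_k(\cR)=k\lambda-\tr(\cR-\lambda\id)_-$. Theorem \ref{Four} applied to $\cR-\lambda\id$ gives $\Ric_L\geq p(n-p)\lambda-4\tr(\cR-\lambda\id)_-=4\Sigma_k(\cR)$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{Degrees}]
By passing to the orientation cover and using the Hodge star operator, it suffices to consider a harmonic form $\omega$ of degree $p$. Let $k=k(p,n)$.

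If $p\leq4$, then Theorem \ref{QuarticFormula}, Theorem \ref{BoundB} and Lemma \ref{Weights} show that
\begin{align*}
\int_M\frac{\tr\cB_\omega}k\,\Sigma_k(\cR)+\frac1{12}|\omega|^2|\nabla\omega|^2\leq0.
\end{align*}
Both terms are nonnegative and hence vanish. In particular $|\omega|^4$ is constant and $\omega$ is parallel. If $\Sigma_k(\cR)>0$ at some point, then $\tr\cB_\omega=0$ there. By Proposition \ref{TraceB}, $\omega$ vanishes at this point and therefore everywhere.

If $p\geq5$, the classical Bochner formula and Corollary \ref{HighDegree} give
\begin{align*}
\int_M4\Sigma_k(\cR)|\omega|^2+|\nabla\omega|^2\leq0,
\end{align*}
and we conclude in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
For $n\geq21$ and $2\leq p\leq\frac n2$ we have $k(p,n)\geq\frac54(n-5)$. Since $\Sigma_k(\cR)/k$ is nondecreasing in $k$, Theorem \ref{Degrees} applies in all these degrees. The last statement follows from Poincar\'e duality.
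\end{proof}

\begin{proof}[Proof of Theorem \ref{Sphere}]
Note that $\Ric\geq\Sigma_{n-1}(\cR)$.

(a) For $n\geq21$ we have $n-1\leq\frac54(n-5)$, so Theorem \ref{Main} applies. As $\Ric>0$, Bochner's theorem gives $b_1(M)=0$.

(b) Suppose that $\lambda_1<0$ at a point $x\in M$. Then $\Sigma_{n-1}(\cR)\geq0$ forces $\lambda_{n-1}>0$ at $x$, so $\cR$ is $k$-positive at $x$ for all $k>n-1$, compare \cite[Remark 5.2]{LRW26}. Since $\frac54(n-5)>n-1$ for $n\geq22$, Theorem \ref{Degrees} shows that $b_2(M)=\ldots=b_{n-2}(M)=0$. Harmonic $1$-forms are parallel because $\Ric\geq0$. A nonzero parallel vector field $Y$ would give an $(n-1)$-dimensional subspace $Y\wedge T_xM$ of the kernel of $\cR$, contradicting $\lambda_{n-1}>0$. Thus $b_1(M)=b_{n-1}(M)=0$.
\end{proof}

\end{document}
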